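# The Dirichlet problem for the Einstein equations with concave timelike boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** The vacuum Einstein equations are considered on a region with a timelike boundary whose induced metric is prescribed. Local well-posedness is known if the Brown–York tensor of the boundary has the signature of the induced metric, while the concave case, in which its negative has this signature, was left open. It is shown that the concave problem is locally well posed in $C^\infty$ if the second fundamental form does not vanish in any null direction of the boundary. This covers walls enclosing a body with positive principal curvatures, seen from outside. Without the extra condition the statement is false: at certain concave walls in static Kasner spacetimes there are smooth boundary data for which even the linearized problem has no solution.

**Contents**

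1. Introduction
2. Linearized Einstein equations near a timelike boundary
3. A wave system with a dynamical boundary condition
4. Well-posedness and ill-posedness at concave boundaries

Appendix A. A Nash–Moser iteration

## 1. Introduction

Initial boundary value problems for the Einstein equations arise in numerical relativity, black hole thermodynamics and holography. Let $S$ be a compact manifold of dimension $n\ge3$ with boundary $\Sigma$, and put $M=\mathbb R\times S$ and $\mathcal C=\mathbb R\times\Sigma$. The Dirichlet problem asks for a Lorentzian metric $g$ with given initial data on $\{0\}\times S$ such that

$$
\operatorname{Ric}(g)=\Lambda g\ \text{ in } M,\qquad g^\top=\gamma\ \text{ on }\mathcal C. \tag{1.1}
$$

Here $\Lambda\in\mathbb R$, $g^\top$ is the induced metric, and $\gamma$ is a prescribed Lorentzian metric. Well-posed problems with other boundary data were found in [11, 12, 15]. Dirichlet data are singled out by the gravitational action and by the definition of quasilocal energy [9]. We refer to [19] for a recent account.

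The difficulty with (1.1) is that its leading boundary symbol is degenerate. This was first observed in Riemannian signature [2, 5, 23], where it was also found that the Brown–York tensor

$$
\Pi=(\operatorname{tr}_\gamma K)\gamma-K
$$

can compensate for the degeneracy. Here $K$ is the second fundamental form with respect to the outer normal. An and Anderson [1] proved local well-posedness of (1.1) in the *convex* case, where $\Pi$ is a Lorentzian metric with the signature of $\gamma$. They point out that their methods do not cover the *concave* case, where $-\Pi$ has this property, although it is the case that arises in exterior problems. To our knowledge it has remained open. Dirichlet walls in symmetric backgrounds were studied mode by mode in [3].

Our approach is taken from the work of Behrndt, Benhellal, Holzmann and Pankrashkin [6] on Dirac operators with critical shell interactions; see also [7]. There the problem is reduced to a block operator on a hypersurface. At critical couplings the leading part of its Schur complement cancels, and the remaining part, which is given by the curvature, determines the essential spectrum. Problem (1.1) is critical in the same sense. The corresponding reduction leads to a Schur complement with the symbol

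$$
\Pi(\xi,\xi)-\frac{2\,\gamma(\Pi\xi,\Pi\xi)}{\kappa}-\kappa\langle\Pi,K\rangle,\qquad \kappa=\gamma(\xi,\xi)^{1/2}. \tag{1.2}
$$

In contrast to [6], the eliminated block is not elliptic, since its symbol $\kappa$ vanishes on the light cone of $\gamma$. The outcome therefore depends on whether this cone meets the null cone of $\Pi$. The two cones are disjoint precisely when

$$
K(\xi,\xi)\neq0\quad\text{for all }\xi\ne0\text{ with }\gamma(\xi,\xi)=0. \tag{1.3}
$$

We prove the following two results.

- If (1.3) holds, then the nonlinear problem (1.1) is locally well posed in $C^\infty$ also in the concave case (Theorem 4.3). Solutions exist, they are unique up to diffeomorphisms fixing the boundary, and they depend continuously on the data. No symmetry or smallness is assumed.
- Without (1.3) the theorem of An and Anderson does not extend to the concave case (Theorem 4.5). At a concave wall in a static Kasner spacetime, the Schur complement has zeros whose imaginary parts grow like $|\xi|^{1/3}$. As a consequence, the linearized problem is unsolvable for suitable smooth data, and the nonlinear problem is unstable.

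The reduction is carried out in Section 2. As in [1, 2, 23], we introduce a normal displacement of the boundary and use the Gauss equation for it. The main new step is the estimate for the reduced system in Section 3. It uses neither the sign of $\Pi$ nor a conserved energy. Instead, (1.3) allows us to write a Riemannian metric as a combination of $\Pi$ and $\gamma$. The critical coupling terms then split into two parts, each controlled by one of the two wave equations involved. Section 4 contains the proofs of the main results, and the iteration scheme is given in Appendix A.

## 2. Linearized Einstein equations near a timelike boundary

In this section we fix the geometric assumptions and replace the linearized Dirichlet problem by a wave system coupled to a scalar equation on $\mathcal C$.

### 2.1. Geometric assumptions

Unless stated otherwise, all objects are smooth up to the boundary. Metrics on $M$ have signature $(-,+,\dots,+)$, the slices $\{t\}\times S$ are spacelike, and $\mathcal C$ is timelike. We write $M_T=[0,T]\times S$ and $\mathcal C_T=[0,T]\times\Sigma$. A section *vanishes in the past* if it vanishes to infinite order at $t=0$. Such sections are extended by zero to $t<0$.

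Let $\nu$ be the outer unit normal of $\mathcal C$, and put

$$
K(X,Y)=g(\nabla_X\nu,Y),\qquad H=\operatorname{tr}_\gamma K,\qquad \Pi=H\gamma-K.
$$

Indices on $\mathcal C$ are raised with $\gamma=g^\top$. We use two conditions.

- **(H1)** On each component of $\mathcal C$, one of the forms $\Pi$, $-\Pi$ on covectors has signature $(-,+,\dots,+)$ and is negative on $dt$.
- **(H2)** Condition (1.3) holds at each point.

A component is called concave if (H1) holds there with $-\Pi$.

**Lemma 2.1.** *If* (H2) *holds, then there are a locally constant function $\sigma$ with values $\pm1$ and a smooth function $c$ on $\mathcal C$ such that*

$$
e:=\sigma\Pi+c\gamma\quad\text{is positive definite.} \tag{2.1}
$$

*Proof.* On the light cone one has $\Pi=-K\ne0$. As $n\ge3$, the set of null lines is connected, so $\sigma\Pi>0$ on it for a locally constant sign $\sigma$. Finsler's lemma [10] states that a quadratic form which is positive on the nonzero zeros of a second form becomes positive definite after adding a suitable multiple of the second form. This gives $c$ at each point. The admissible values of $c$ form an open interval, so a partition of unity gives a smooth choice. ∎

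We put $\mathcal R(g)=\operatorname{Ric}(g)-\Lambda g$ and encode the data as follows.

**Definition 2.2.** A *formal solution* is a metric $g_0$ on some $M_{T_0}$ such that $\mathcal R(g_0)$ vanishes in the past. A *solution with the data of $g_0$* is a metric $g$ on some $M_T$ such that $\mathcal R(g)=0$, $g^\top=g_0^\top$, and $g-g_0$ vanishes in the past.

The existence of a formal solution expresses the constraint equations and the compatibility conditions of all orders at the corner $\{0\}\times\Sigma$. It is necessary for the existence of a smooth solution. The jet at the corner, including the corner angle, is thus regarded as part of the data.

### 2.2. Reduction to the boundary

Let $g$ be a metric, not necessarily Einstein, and write $\mathcal R=\mathcal R(g)$. A prime denotes linearization at $g$, and $*$ denotes a contraction with coefficients depending on $g$. Set

$$
\mathsf Gh=h-\tfrac12(\operatorname{tr}h)g,\qquad \beta h=\operatorname{div}\mathsf Gh,\qquad \delta^*V=\tfrac12\mathcal L_Vg .
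$$

The following identities are standard [8, Chapter 1]:

$$
\begin{gathered}
\mathcal R'h=\mathcal Ph+\delta^*\beta h,\qquad \mathcal R'(\mathcal L_Xg)=\mathcal L_X\mathcal R,\\
\beta\mathcal R=0,\qquad 2\beta\delta^*V=\nabla^\mu\nabla_\mu V+\operatorname{Ric}(V).
\end{gathered}\tag{2.2}
$$

Here $\mathcal P+\frac12\nabla^\mu\nabla_\mu$ has order zero. The Gauss equation reads

$$
(\mathsf G\mathcal R)(\nu,\nu)=\tfrac12\big(H^2-\langle K,K\rangle-R_\gamma+(n-1)\Lambda\big).
$$

If $\mathcal H$ denotes the linearization of its right-hand side, then

$$
\mathcal Hh=(\mathsf G\mathcal R'h)(\nu,\nu)+\mathcal R*h. \tag{2.3}
$$

For a vector field $X$ with $X=f\nu$ on $\mathcal C$ one has

$$
(\mathcal L_Xg)^\top=2fK,\qquad K'(\mathcal L_Xg)=-\nabla^2f+O(f). \tag{2.4}
$$

Here and below $O(\cdot)$, applied to sections, stands for an expression which is pointwise linear in the listed quantities.

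We seek solutions of $\mathcal R'h=F$, $h^\top=0$ in the form $h=u+\mathcal L_Xg$. This leads to the *reduced system* for a symmetric tensor $u$ on $M$ and a function $f$ on $\mathcal C$:

$$
\begin{aligned}
&\mathcal Pu=F&&\text{in }M,\\
&u^\top=-2fK,\qquad u(\nu,\nu)=-2fH&&\text{on }\mathcal C,\\
&(\beta u)^\top=0,\qquad \mathcal Hu=(\mathsf GF)(\nu,\nu)&&\text{on }\mathcal C.
\end{aligned}\tag{2.5}
$$

**Lemma 2.3.** *Let $(u,f)$ satisfy the second line of* (2.5), *and put $\omega=u(\nu,\cdot)^\top$. Then*

$$
\begin{aligned}
(\beta u)^\top&=(\nabla_\nu u)(\nu,\cdot)^\top+2\Pi(df,\cdot)+O(\omega,f),\\
\mathcal Hu&=-\Pi^{ab}\nabla_a\nabla_bf-\Pi^{ab}\nabla_a\omega_b+\tfrac12\langle\Pi,(\nabla_\nu u)^\top\rangle+O(f,df).
\end{aligned}\tag{2.6}
$$

*Proof.* For any $u$, with $\phi=u(\nu,\nu)$, the Gauss–Weingarten formulas and the variation formula for the scalar curvature give

$$
\begin{aligned}
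(\beta u)^\top&=(\nabla_\nu u)(\nu,\cdot)^\top+\operatorname{div}_\gamma u^\top-\tfrac12d(\phi+\operatorname{tr}u^\top)+(H+K)\omega,\\
K'u&=\tfrac12(\nabla_\nu u)^\top-\delta_\gamma^*\omega-\tfrac12\phi K+O(u^\top),\\
R_\gamma'u&=\operatorname{div}_\gamma\operatorname{div}_\gamma\big(u^\top-(\operatorname{tr}u^\top)\gamma\big)+O(u^\top).
\end{aligned}\tag{2.7}
$$

Moreover, $\mathcal Hu=\langle\Pi,K'u\rangle-\frac12R'_\gamma u+O(u^\top)$. It remains to insert $\phi=\operatorname{tr}u^\top$ and $u^\top-(\operatorname{tr}u^\top)\gamma=2f\Pi$. ∎

The next lemma shows that the gauge condition propagates, up to an error proportional to $\mathcal R$.

**Lemma 2.4.** *Let $(u,f)$ solve* (2.5) *with $\beta F=0$, and put $V=\beta u$. Then $\mathcal R'u=F+\delta^*V$ and*

$$
\begin{aligned}
&\nabla^\mu\nabla_\mu V+\operatorname{Ric}(V)=\nabla\mathcal R*u+\mathcal R*\nabla u&&\text{in }M,\\
&V^\top=0,\qquad(\nabla_\nu V)(\nu)-HV(\nu)=\mathcal R*u&&\text{on }\mathcal C.
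\end{aligned}\tag{2.8}
$$

*Proof.* The first identity follows from (2.2). Linearizing $\beta\mathcal R=0$ gives $\beta\mathcal R'u=\nabla\mathcal R*u+\mathcal R*\nabla u$, and hence the wave equation. By (2.3) and the last condition in (2.5) we have $(\mathsf G\delta^*V)(\nu,\nu)=\mathcal R*u$. Finally,

$$
2(\mathsf G\delta^*V)(\nu,\nu)=(\nabla_\nu V)(\nu)-\operatorname{div}_\gamma V^\top-HV(\nu).\qquad∎
$$

**Remark 2.5.** The following formal computation explains (1.2) and is not used in the proofs. On plane waves with tangential frequency $\xi$ which decay away from a flat wall, $\nabla_\nu$ acts as $\kappa$. For $h^\top=0$ the condition $\beta h=0$ is given by the left matrix below, acting on $(\omega,\phi)$. The expressions (2.6) are given to leading order by the right matrix, acting on $(\omega,f)$:

$$
\begin{pmatrix}\kappa&-\frac i2\xi\\ i\langle\xi,\cdot\rangle&\frac\kappa2\end{pmatrix},\qquad
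\begin{pmatrix}\kappa&2i\Pi\xi\\ -i\langle\Pi\xi,\cdot\rangle&\Pi(\xi,\xi)-\kappa\langle\Pi,K\rangle\end{pmatrix}.
$$

The Schur complement of the upper left block vanishes identically for the first matrix and equals (1.2) for the second.

## 3. A wave system with a dynamical boundary condition

In this section we solve a class of linear systems containing (2.5). The Schur complement is inverted by a Neumann series around its leading part $\Pi^{ab}\nabla_a\nabla_b$.

### 3.1. The system, function spaces, and classical estimates

Fix $t$-independent Riemannian metrics and metric connections $D$ on $TM$, on $T\mathcal C$, and on a vector bundle $E$ over $M$. Put

$$
\Box=g^{\mu\nu}D_\mu D_\nu,\qquad\Box_\gamma=\gamma^{ab}D_aD_b,\qquad\Box_\Pi=\Pi^{ab}D_aD_b.
$$

In this section $\Pi$ is any symmetric tensor on $\mathcal C$ satisfying (H1) and (2.1). We consider

$$
\begin{aligned}
&\Box u+\mathcal Bu=F&&\text{in }M,\\
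&(1-\pi)(u-af-F_0)=0&&\text{on }\mathcal C,\\
&\pi(D_\nu u-\mathcal A_1f-bu-F_1)=0&&\text{on }\mathcal C,\\
&\Box_\Pi f=\mathcal A_2u+b'(1-\pi)D_\nu u+\mathcal A_3f+F_2&&\text{on }\mathcal C.
\end{aligned}\tag{3.1}
$$

Here $\pi$ is a projection in $E|_{\mathcal C}$, $\mathcal B$ is a first order differential operator on $M$, the $\mathcal A_j$ are first order differential operators on $\mathcal C$, and $a,b,b'$ have order zero. We write $\mathfrak c$ for the collection of all coefficients, including $g$ and $\Pi$, and $\mathbf F=(F,F_0,F_1,F_2)$.

By Lemma 2.3, system (2.5) has this form, with $\pi$ the projection onto the mixed component $\omega$. Dirichlet–Robin problems such as (2.8) are included by taking $a=0$ and $\mathcal A_1=0$.

Until Proposition 3.4 the coefficients are defined for all $t\in\mathbb R$ and are independent of $t$ for large $|t|$. We work in the class $\mathcal F$ of smooth sections which vanish for $t\le0$ and whose derivatives are all $O(e^{\lambda_0t})$, with $\lambda_0$ large and fixed. For given $f$, the first three lines of (3.1) form a Dirichlet–Robin problem. For a given right-hand side, the last line is a Cauchy problem on $\mathcal C$. Both are uniquely solvable in $\mathcal F$ by the classical energy method; see [13, Chapters 23, 24] and [14].

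For $\lambda>\lambda_0$ put

$$
\|u\|_k^2=\sum_{j\le k}\lambda^{2(k-j)}\int_Me^{-2\lambda t}|D^ju|^2,\qquad
|f|_s=\big\|(\lambda^2+D^*D)^{s/2}e^{-\lambda t}f\big\|_{L^2(\mathcal C)},
$$

and let $(\cdot,\cdot)$ be the scalar product associated with $|\cdot|_0$. Below $\lambda$ is large. Constants $C$ depend on finitely many derivatives of $\mathfrak c$ and on lower bounds in the nondegeneracy assumptions, but not on $\lambda$. We use freely that

$$
\begin{gathered}
|(f,f')|\le|f|_s|f'|_{-s},\qquad |f|_s\le\lambda^{-1/2}|f|_{s+1/2},\\
|u|_{k-1/2}\le C\|u\|_k\quad(k\geq1),\qquad\lambda\|u\|_0\le\|D_tu\|_0.
\end{gathered}
$$

We need three classical estimates. There are vector fields $Z$ and $Y$ tangent to $\mathcal C$ such that, for $z,\varphi\in\mathcal F$ and $k\in\{0,1\}$,

$$
\lambda\|z\|_1^2\le C\lambda^{-1}\|\Box z\|_0^2+(D_\nu z,D_Zz), \tag{3.2}
$$

$$
\lambda\|z\|_{k+1}^2+|D_\nu z|_k^2\le C\big(\lambda^{-1}\|\Box z\|_k^2+|z|_{k+1}^2\big), \tag{3.3}
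$$

$$
\lambda|\varphi|_1^2\le(\Box_\Pi\varphi,D_Y\varphi). \tag{3.4}
$$

Estimates (3.2) and (3.4) are the energy inequalities for multipliers which are timelike for $g$ and for $\pm\Pi$, respectively. Constants and signs are absorbed into $Z$ and $Y$. Estimate (3.3) is the usual one for the Dirichlet problem, obtained by adding a normal multiplier [13, Section 24.1], [16].

### 3.2. Separating the two cones

Choose finitely many vector fields $X_j$ on $\mathcal C$ with

$$
\sum_jX_j^aX_j^b=e^{ab},
$$

where $e$ is given by (2.1). Extend them to a collar so that they span the tangent spaces of hypersurfaces parallel to $\mathcal C$, and write $D_j=D_{X_j}$. The following lemma is the only place where (H2) enters.

**Lemma 3.1.** *Let $\mathcal A$ and $\mathcal A'$ be first order differential operators on $\mathcal C$ with values in the same bundle. Then for $\omega,f\in\mathcal F$,*

$$
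\Big|\sum_j(\mathcal AD_j\omega,\mathcal A'D_jf)\Big|\le C\Big(|\Box_\gamma\omega|_0|f|_2+|\omega|_{3/2}|\Box_\Pi f|_{1/2}+\lambda^{1/2}|\omega|_{3/2}|f|_2\Big).
$$

*Proof.* Take adjoints with respect to $(\cdot,\cdot)$, so that the adjoint of a vector field is its negative plus a function of size $O(\lambda)$. Let $\mathcal E$ denote any sum of $O(\lambda)$ times a third order operator and $O(\lambda^2)$ times a second order operator. Then $|\mathcal Ef|_{-1}\le C\lambda|f|_2$.

Comparing principal symbols and using (2.1), we find a second order operator $\mathcal Q$, independent of $\lambda$, such that

$$
\sum_jD_j^*\mathcal A^*\mathcal A'D_j=\mathcal Q\,e^{ab}D_aD_b+\mathcal E=\sigma\mathcal Q\,\Box_\Pi+\Box_\gamma^*\,c\,\mathcal Q+\mathcal E.
$$

Hence the sum to be estimated equals

$$
(\omega,\sigma\mathcal Q\Box_\Pi f)+(\Box_\gamma\omega,c\mathcal Qf)+(\omega,\mathcal Ef).
$$

The claim follows by duality and from $\lambda|\omega|_1\le\lambda^{1/2}|\omega|_{3/2}$. ∎

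For $f\in\mathcal F$, let $u$ solve the first three lines of (3.1). Let $\tilde f$ solve the last line, with $\Box_\Pi\tilde f$ on the left and with $u,f$ on the right. Solutions of (3.1) are the fixed points of $f\mapsto\tilde f$. Put

$$
[f]=|f|_2+|\Box_\Pi f|_{1/2},\qquad\mathfrak d=\|F\|_1+|F_0|_2+|F_1|_{3/2}+|F_2|_1 .
$$

**Lemma 3.2.** *For large $\lambda$ one has*

$$
\|u\|_2+[\tilde f]\le C\lambda^{-1/2}\big([f]+\mathfrak d\big). \tag{3.5}
$$

*Proof.* Write $U=\|u\|_2$ and $N=[f]+\mathfrak d$. Extend $\pi$ and $\nu$ to the collar, and let $\chi$ be a cutoff supported there with $\chi=1$ near $\mathcal C$. Set $\omega=\chi\pi u$ and $w=u-\omega$. Since $\Box$ has a scalar principal symbol,

$$
\|\Box\omega\|_1+\|\Box w\|_1\le C(N+U).
$$

On $\mathcal C$ we have

$$
w=(1-\pi)(af+F_0),\qquad D_\nu\omega=\pi\mathcal A_1f+\pi F_1+O(u). \tag{3.6}
$$

*Step 1: boundary traces.* Estimate (3.3) with $k=1$ gives

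$$
\lambda^{1/2}\|w\|_2+|D_\nu w|_1\le C(N+U). \tag{3.7}
$$

Next apply (3.3) with $k=0$ to $z=D_\nu\omega$. We have $\|\Box z\|_0\le C(N+U)$, and $|z|_1\le C(N+U)$ by (3.6). Thus $|D_\nu D_\nu\omega|_0\le C(N+U)$. On $\mathcal C$ the operator $\Box-D_\nu D_\nu-\Box_\gamma$ is of first order. Therefore

$$
|\Box_\gamma\omega|_0\le C(N+U). \tag{3.8}
$$

This bound does not hold for general second derivatives of $\omega$. For improved trace regularity of this kind see [22].

*Step 2: the estimate for $u$.* The hypersurfaces in the collar are noncharacteristic, so

$$
\|\omega\|_2\le C\Big(\sum_j\|D_j\omega\|_1+\|\Box\omega\|_0\Big).
$$

By (3.6) we have $D_\nu D_j\omega=\pi\mathcal A_1D_jf+\rho_j$ on $\mathcal C$, with $|\rho_j|_{1/2}\le C(N+U)$. Also $|D_ZD_j\omega|_{-1/2}\le CU$. Apply (3.2) to $z=D_j\omega$ and sum over $j$ before taking absolute values. This yields

$$
\lambda\|\omega\|_2^2\le C(N+U)^2+C\Big|\sum_j(D_ZD_j\omega,\pi\mathcal A_1D_jf)\Big|.
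$$

By Lemma 3.1 and (3.8), the last term is at most $C(N+U)N+C\lambda^{1/2}UN$. Together with (3.7) we obtain

$$
\lambda U^2\le C(N+U)^2+C\lambda^{1/2}UN.
$$

Hence $U\le C\lambda^{-1/2}N$ for large $\lambda$.

*Step 3: the estimate for $\tilde f$.* On $\mathcal C$ one has $(1-\pi)D_\nu u=(1-\pi)D_\nu w+O(u)$. By (3.6) and (3.7) it follows that

$$
\Box_\Pi\tilde f=\mathcal A_2\omega+\rho,\qquad|\rho|_1\le CN.
$$

Consequently,

$$
|\Box_\Pi\tilde f|_{1/2}\le C(U+\lambda^{-1/2}N)\le C\lambda^{-1/2}N. \tag{3.9}
$$

Now apply (3.4) to $\varphi=D_j\tilde f$ and sum over $j$:

$$
\lambda|\tilde f|_2^2\le C\big(|\tilde f|_2+N\big)|\tilde f|_2+C\Big|\sum_j(\mathcal A_2D_j\omega,D_YD_j\tilde f)\Big|.
$$

By Lemma 3.1, (3.8), (3.9) and Step 2, the last term is at most $CN|\tilde f|_2+C\lambda^{-1}N^2$. Thus $|\tilde f|_2\le C\lambda^{-1}N$, which completes the proof. ∎

### 3.3. Higher derivatives and solvability

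Fix a finite family of $t$-independent vector fields on $M$ which are tangent to $\mathcal C$ and generate all such fields. Let $D^\alpha$ denote products of derivatives along these fields. Put $[f]_m=\sum_{|\alpha|\le m}[D^\alpha f]$, and let $\mathfrak d_m$ be defined like $\mathfrak d$ with all indices increased by $m$. In what follows $r$ is a sufficiently large integer depending only on $n$, which may increase finitely many times.

**Lemma 3.3.** *There are constants $C_m$ and $\lambda_m$, uniform for $\mathfrak c$ in a small $C^r$-neighborhood of given coefficients, such that for $\lambda\ge\lambda_m$*

$$
\|u\|_{m+2}+[\tilde f]_m\le\tfrac12[f]_m+C_m\mathfrak d_m+C_m\|\mathfrak c\|_{C^{m+r}}\big([f]+\mathfrak d\big).
$$

*Here $\pi$ and $g|_{\mathcal C}$ are kept fixed.*

*Proof.* For $|\alpha|\le m$, the triple $(D^\alpha u,D^\alpha f,D^\alpha\tilde f)$ satisfies the same equations, with the data $D^\alpha\mathbf F$ modified by commutators. In the four lines of (3.1) the commutators contain, respectively, at most

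- $m+1$ derivatives of $u$;
- $m-1$ derivatives of $u$, $f$ and $F_0$;
- $m$ derivatives of $u$ and $f$, and $m-1$ derivatives of $F_1$;
- $m$ derivatives of $u$, and $m+1$ derivatives of $f$ and $\tilde f$.

Put $N_i=\|u\|_{i+2}+|f|_{i+2}+|\tilde f|_{i+2}$. By the trace inequality, the modified data have $\mathfrak d$-norm at most

$$
C_m\mathfrak d_m+C_m\sum_{j\le m}\|\mathfrak c\|_{C^{j+r}}N_{m-j}\le C_m\big(\mathfrak d_m+N_m+\|\mathfrak c\|_{C^{m+r}}N_0\big).
$$

The last step is the interpolation inequality, which is uniform in $\lambda$.

Solving the first line of (3.1) for the second normal derivative, and using induction on the number of normal derivatives, we also get

$$
\|u\|_{m+2}\le C_m\Big(\sum_{|\alpha|\le m}\|D^\alpha u\|_2+\|F\|_m+\|u\|_{m+1}+\|\mathfrak c\|_{C^{m+r}}\|u\|_2\Big).
$$

Now apply (3.5) to each differentiated triple. The terms $[f]_m$ and $N_m$ acquire the factor $C_m\lambda^{-1/2}$, and $\|u\|_{m+1}\le\lambda^{-1}\|u\|_{m+2}$. For large $\lambda$ these terms can be absorbed, and $N_0$ is bounded by (3.5). ∎

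**Proposition 3.4.** *Let coefficients $\mathfrak c_0$ satisfying* (H1) *and* (2.1) *be given on $M_{T_0}$. There are $\delta>0$ and constants $C_m$, independent of $T\in(0,T_0]$, with the following property. Let $\mathfrak c$ be coefficients on $M_T$ with the same $\pi$ and $g|_{\mathcal C}$ as $\mathfrak c_0$, such that $\mathfrak c-\mathfrak c_0$ vanishes in the past and $\|\mathfrak c-\mathfrak c_0\|_{C^r}\le\delta$. Then for all data $\mathbf F$ vanishing in the past,* (3.1) *has a unique smooth solution on $M_T$ vanishing in the past, and*

$$
\|u\|_{C^m}+\|f\|_{C^m}\le C_m\big(\|\mathbf F\|_{C^{m+r}}+\|\mathfrak c\|_{C^{m+r}}\|\mathbf F\|_{C^r}\big). \tag{3.10}
$$

*The constants are uniform for $\mathfrak c_0$ in a compact smooth family.*

*Proof.* Extend $\mathfrak c_0$ to a slightly larger time interval. Compose it with a function of $t$ which takes values in that interval, is the identity on $[0,T_0]$, and is constant for large $|t|$. The assumptions on $\mathfrak c_0$ are pointwise and open, so they persist. Extend $\mathfrak c-\mathfrak c_0$ and $\mathbf F$ to sections supported in $0\le t\le T+1$ by a Seeley extension operator in $t$. It is bounded in every $C^m$, uniformly in $T$.

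Iterate $f\mapsto\tilde f$, starting from $0$. The differences of consecutive iterates solve the problem with zero data. By Lemmas 3.2 and 3.3 they are summable in $[\cdot]_m$ for each $m$ and large $\lambda$, and the corresponding differences of $u$ are summable in $\|\cdot\|_{m+2}$. The limit is a smooth solution. For this solution (3.5) gives $[f]\le C\mathfrak d$. Lemma 3.3 with $\lambda=\lambda_m$ and the Sobolev embedding then give (3.10).

For uniqueness, extend a solution with zero data on $M_T$ to a smooth pair with compact support. Its data are supported in $t\ge T$. Hence (3.5) with $\tilde f=f$ gives $\|u\|_2+|f|_2\le C\lambda^2e^{-\lambda T}$. Letting $\lambda\to\infty$ shows that $u$ and $f$ vanish for $t<T$. ∎

## 4. Well-posedness and ill-posedness at concave boundaries

The main results of the paper are Theorems 4.3 and 4.5. The first follows from Proposition 3.4 by a Newton iteration, and the second from a zero of the Schur complement.

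### 4.1. Existence, uniqueness, and stability

Let $g_0$ be a formal solution satisfying (H1) and (H2) on $\mathcal C_{T_0}$, and let $T\le T_0$. Denote by $\mathcal V_T$ the space of symmetric 2-tensors on $M_T$ which vanish in the past and whose components all vanish on $\mathcal C$. Norms are taken over $M_T$, and constants do not depend on $T$.

**Lemma 4.1.** *There are $d\ge2$ and $\delta>0$ such that for every $v\in\mathcal V_T$ with $\|v\|_{C^d}\le\delta$ there is $h\in\mathcal V_T$ satisfying*

$$
\begin{gathered}
\|h\|_{C^m}\le C_m\big(1+\|v\|_{C^{m+d}}\big),\qquad\|h\|_{C^0}\le C\|\mathcal R\|_{C^d},\\
\|\mathcal R+\mathcal R'h\|_{C^0}\le C\|\mathcal R\|_{C^d}^2,
\end{gathered}\tag{4.1}
$$

*where $\mathcal R$ and $\mathcal R'$ are evaluated at $g=g_0+v$.*

*Proof.* The coefficients of (2.5) are smooth functions of the 3-jet of $g$. Hence

$$
\|\mathfrak c\|_{C^m}+\|\mathcal R\|_{C^m}\le C_m(1+\|v\|_{C^{m+3}}).
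$$

Use Proposition 3.4 to solve (2.5) with $F=-\mathcal R$, and note that $\beta F=0$. In a collar choose a vector field $X$, affine in the normal variable up to a fixed cutoff, such that on $\mathcal C$

$$
X=f\nu,\qquad g(\nabla_\nu X,\nu)=fH,\qquad g(\nabla_\nu X,\cdot)^\top=-\omega-df .
$$

Then $h=u+\mathcal L_Xg$ vanishes on $\mathcal C$, so $h\in\mathcal V_T$. For $d$ large, the first two estimates follow from (3.10).

By Lemma 2.4 and (2.2),

$$
\mathcal R+\mathcal R'h=\delta^*V+\mathcal L_X\mathcal R.
$$

Applying (3.10) to (2.8) gives $\|V\|_{C^1}\le C\|\mathcal R\|_{C^{r+2}}\|u\|_{C^{r+2}}$. Moreover, $\|u\|_{C^{r+2}}+\|X\|_{C^1}\le C\|\mathcal R\|_{C^d}$ for $d$ large. This proves the last estimate. ∎

**Lemma 4.2.** *Assume in addition that $\mathcal R(g_0)=0$. There is an integer $d$ such that every $h$ which vanishes in the past and has $h^\top=0$ satisfies*

$$
\|h\|_{C^0}\le C\big(\|\mathcal R'h\|_{C^d}+\|\beta h\|_{C^d}\big).
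$$

*Proof.* Let $X$ be the solution, vanishing in the past, of the Dirichlet–Robin problem

$$
\beta(\mathcal L_Xg_0)=\beta h,\qquad X^\top=0,\qquad 2g_0(\nabla_\nu X,\nu)-2Hg_0(X,\nu)=h(\nu,\nu).
$$

Put $f=g_0(X,\nu)$ and $u=h-\mathcal L_Xg_0$. Then $\beta u=0$ and $\mathcal R'u=\mathcal R'h$. By (2.3) and (2.4), the pair $(u,f)$ solves (2.5) with $F=\mathcal R'h$. Hence (3.10) bounds $u$ and $f$ in terms of $\mathcal R'h$.

The field $X$ also solves the Dirichlet problem with source $\beta h$ and boundary value $f\nu$. Therefore (3.10), with $\pi=0$, bounds $\|X\|_{C^1}$ as required. ∎

**Theorem 4.3 (Well-posedness).** *Let $n\ge3$, and let $g_0$ be a formal solution satisfying* (H1) *and* (H2) *at $t=0$. Any component of the boundary may be concave. Then the following holds.*

(a) *For some $T>0$ there is a smooth solution $g$ on $M_T$ with the data of $g_0$.*

(b) *Any two such solutions are isometric near $t=0$, by a diffeomorphism which is the identity on $\mathcal C$ and agrees with the identity to infinite order at $t=0$.*

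(c) *Suppose that $\mathcal R(g_0)=0$ on $M_T$ and that* (H1), (H2) *hold on $\mathcal C_T$. Let $g_0^\epsilon$ be a smooth family of formal solutions with $g_0^0=g_0$. Then for small $\epsilon>0$ there is a solution $g_\epsilon$ on $M_T$ with the data of $g_0^\epsilon$, and for every $m$*

$$
\|g_\epsilon-g_0\|_{C^m}=O(\epsilon^{4/5}).
$$

(d) *Under the assumptions on $g_0$ in* (c), *for every $\tau$ on $\mathcal C_T$ vanishing in the past, the linearized problem $\mathcal R'h=0$, $h^\top=\tau$ has a smooth solution vanishing in the past.*

*Proof.* (a) The conditions (H1) and (H2) are open, so they hold on some $\mathcal C_{T_0}$. Since $\|\mathcal R(g_0)\|_{C^0(M_T)}\to0$ as $T\to0$, the claim follows from Lemma 4.1 and Proposition A.1.

(b) Let $g_1,g_2$ be two solutions, and extend $g_1$ smoothly beyond its domain. Solve the wave map equation from $(M,g_2)$ to $(M,g_1)$ for a map $\Psi$ which is the identity on $\mathcal C$ and agrees with the identity to infinite order at $t=0$. This is a semilinear Dirichlet problem with compatible data, so it has a smooth solution for short time. For short time $\Psi$ is a diffeomorphism between neighborhoods of $t=0$.

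Replace $g_2$ by $\Psi_*g_2$ and put $h=g_2-g_1$. Then $h$ vanishes in the past, $h^\top=0$, and the identity is a wave map. With $g_1$ as background, both $\mathcal R'h$ and $\beta h$ are therefore at least quadratic in $h$, and each term contains at most two derivatives in total. Lemma 4.2 and interpolation give, for small $T$,

$$
\|h\|_{C^0}\le C\|h\|_{C^0}\|h\|_{C^{d+2}}.
$$

The last factor tends to $0$ as $T\to0$, so $h=0$ for small $T$.

(c) Apply Proposition A.1 to $g_0^\epsilon$. The constants are uniform in $\epsilon$, and $\|\mathcal R(g_0^\epsilon)\|_{C^0}=O(\epsilon)$.

(d) Extend $\tau$ to a tensor $\tilde\tau$ vanishing in the past, and solve (2.5) with $F=-\mathcal R'\tilde\tau$. As $\mathcal R=0$, we have $\beta F=0$, and (2.8) gives $V=0$. Then $h=\tilde\tau+u+\mathcal L_Xg_0$ is a solution for any $X$ which vanishes in the past and equals $f\nu$ on $\mathcal C$. ∎

For an example, let $S$ be a flat torus from which a body with principal curvatures $k_i>0$ has been removed, and let $g_0$ be the static flat metric. With $k=\sum_ik_i$ one finds

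$$
-\Pi(\xi,\xi)=-k\,\xi_0^2+\sum_i(k-k_i)\xi_i^2,\qquad K(\xi,\xi)=-\sum_ik_i\xi_i^2 .
$$

The boundary is concave and (H2) holds. Theorem 4.3 applies to this exterior problem and to all nearby compatible data.

### 4.2. Concave walls with intersecting cones

Let $n=3$ and $\Lambda=0$. Consider the Ricci-flat static Kasner metric

$$
g_0=dx^2-x^{2p_0}dt^2+x^{2p_1}dy_1^2+x^{2p_2}dy_2^2,\qquad x\ge1, \tag{4.2}
$$

where

$$
\sum_ap_a=\sum_ap_a^2=1,\qquad p_1<p_0<p_2.
$$

An example is $(p_0,p_1,p_2)=(\frac37,-\frac27,\frac67)$. Choose $\eta_1,\eta_2>0$ with

$$
\eta_1^2+\eta_2^2=1,\qquad p_1\eta_1^2+p_2\eta_2^2=p_0,
$$

and let $y_j$ have period $2\pi/\eta_j$.

On $\mathcal C=\{x=1\}$ we have $\nu=-\partial_x$. As endomorphisms, $K=-\operatorname{diag}(p_a)$ and $\Pi=-\operatorname{diag}(1-p_a)$. All $p_a$ are less than $1$, so (H1) holds and the wall is concave. Condition (H2) fails at $\xi=(1,\eta_1,\eta_2)$.

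**Lemma 4.4.** *There are $c,C>0$ such that for every large $\mu\in\mathbb N$ there is a smooth complex tensor*

$$
k_\mu=e^{i\xi\cdot y}\hat k_\mu(x),\qquad \xi\cdot y=\xi_0t+\mu\eta_1y_1+\mu\eta_2y_2,
$$

*with the following properties.*

(a) *$\xi_0=\mu+O(\mu^{1/3})$ and $\operatorname{Im}\xi_0\ge c\mu^{1/3}$.*

(b) *$\hat k_\mu$ is supported in $x\le1+\mu^{-1/2}$, and $\|\hat k_\mu\|_{C^2}\le\mu^C$.*

(c) *$k_\mu^\top=0$ and $K'k_\mu=\big(\xi\otimes\xi+O(\mu^{4/3})\big)e^{i\xi\cdot y}$ on $\mathcal C$.*

(d) *$|\operatorname{Ric}'k_\mu|\le Ce^{-c\mu^{1/6}}$ for $t\ge0$.*

*Proof.* Put $s=(p_0-p_1)(p_2-p_0)>0$, and define $\zeta_0$ by

$$
\zeta_0^3=-\frac{2s}{1-p_0},\qquad\arg\zeta_0=-\frac\pi3 .
$$

Let $\zeta$ range over a small closed disc around $\zeta_0$ on which $\operatorname{Re}\zeta>0$ and $\operatorname{Im}\zeta^2<0$. Set

$$
\kappa=\mu^{2/3}\zeta,\qquad\xi_0=(\mu^2-\kappa^2)^{1/2}=\mu-\tfrac12\zeta^2\mu^{1/3}+O(\mu^{-1/3}).
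$$

Then (a) holds, and a direct computation gives

$$
\begin{gathered}
\gamma(\xi,\xi)=\kappa^2,\qquad K(\xi,\xi)=-p_0\kappa^2,\qquad\Pi(\xi,\xi)=-(1-p_0)\kappa^2,\\
\gamma(\Pi\xi,\Pi\xi)=s\mu^2+(1-p_0)^2\kappa^2 .
\end{gathered}\tag{4.3}
$$

*Step 1: the interior equation.* We use components in the orthonormal frame $\partial_x$, $x^{-p_a}\partial_a$, which is parallel in $x$. For $u=e^{i\xi\cdot y}\hat u(x)$ the equation $\mathcal Pu=0$ reads

$$
\hat u''+x^{-1}\hat u'=\big(q(x)+O(\mu)\big)\hat u,\qquad q(x)=g_0^{-1}(\xi,\xi).
$$

By (4.3) we have $q(1)=\kappa^2$ and $q'(1)=-2p_0\kappa^2$, while $q''=O(\mu^2)$. Hence $q=\kappa^2+O(\mu)$ on $I=[1,1+\mu^{-1/2}]$. In the variable $\rho=\mu^{2/3}(x-1)\in[0,\mu^{1/6}]$ the equation becomes

$$
\partial_\rho^2\hat u=\zeta^2\hat u+B_0\hat u+B_1\partial_\rho\hat u,\qquad B_0,B_1=O(\mu^{-1/3}), \tag{4.4}
$$

with matrices $B_j$ holomorphic in $\zeta$.

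Extend the $B_j$ by zero to $\rho>\mu^{1/6}$. Use a Neumann series with the Dirichlet Green function of $-\partial_\rho^2+\zeta^2$ on the half-line, in the $C^1$ norm with weight $e^{c\rho}$, where $0<c<\operatorname{Re}\zeta$. For each value of $\hat u|_{\mathcal C}$ this gives a solution, holomorphic in $\zeta$, with

$$
|\hat u|+|\partial_\rho\hat u|\le Ce^{-c\rho}\big|\hat u|_{\mathcal C}\big|,\qquad\nabla_\nu u=\big(\kappa+O(\mu^{1/3})\big)u\ \text{ on }\mathcal C. \tag{4.5}
$$

The last error term is a matrix.

*Step 2: the Schur complement.* Take $f=e^{i\xi\cdot y}$ and impose the second line of (2.5). We omit the factor $e^{i\xi\cdot y}$. By (2.6) and (4.5), the condition $(\beta u)^\top=0$ determines $\omega$ holomorphically in $\zeta$, and

$$
\omega=-2i\kappa^{-1}\Pi\xi+O(1)=O(\mu^{1/3}).
$$

It follows that $(\nabla_\nu u)^\top=O(\mu^{2/3})$. By (2.6) and (4.3),

$$
\mathcal Hu=\Pi(\xi,\xi)-\frac{2\gamma(\Pi\xi,\Pi\xi)}\kappa+O(\mu)=-\mu^{4/3}\Big((1-p_0)\zeta^2+\frac{2s}\zeta+O(\mu^{-1/3})\Big).
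$$

By Rouché's theorem this function has a zero in the disc for all large $\mu$. Fix such a zero. Then $(u,f)$ solves (2.5) with $F=0$ for $x\in I$.

*Step 3: the gauge condition.* Write $V=\beta u=e^{i\xi\cdot y}\hat v(x)$. By Lemma 2.4, $\hat v$ satisfies an equation of the form (4.4) on $[0,\mu^{1/6}]$. The boundary conditions in (2.8) give

$$
\langle\partial_\rho\hat v,\hat v\rangle=O(\mu^{-2/3})|\hat v|^2\quad\text{at }\rho=0,
$$

where $\langle\cdot,\cdot\rangle$ is the Hermitian product of components. At $\rho=\mu^{1/6}$ both $\hat v$ and $\partial_\rho\hat v$ are $O(\mu^Ce^{-c\mu^{1/6}})$ by (4.5).

Pair the equation with $\hat v$, multiply by $\bar\zeta$, integrate, and take real parts. The main term is

$$
\operatorname{Re}\zeta\int\big(|\partial_\rho\hat v|^2+|\zeta|^2|\hat v|^2\big)\,d\rho.
$$

For large $\mu$ it absorbs the perturbation and the boundary term at $\rho=0$. Using the equation once more and decreasing $c$, we obtain $\|\hat v\|_{C^1(I)}=O(e^{-c\mu^{1/6}})$. Hence $\operatorname{Ric}'u=\delta^*V$ is exponentially small for $x\in I$ and $t\ge0$.

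*Step 4: cutting off.* Let $\chi=\chi_0(\mu^{1/2}(x-1))$, where $\chi_0=1$ on $[0,\frac12]$ and $\chi_0=0$ on $[\frac34,\infty)$. Put

$$
X=-\chi f\partial_x,\qquad k_\mu=\chi u+\mathcal L_Xg_0 .
$$

Then (b) is clear. Property (d) follows from Step 3, (4.5) and $\operatorname{Ric}'(\mathcal L_Xg_0)=0$. Property (c) follows from (2.4), since $K'u=O(\mu^{4/3})$ by (2.7). ∎

We now use $k_\mu$ as a test function, following the duality argument for ill-posedness that goes back to Lax [17]. Let $U_T=\{t\le T,\ 1\le x\le1+T\}$.

**Theorem 4.5 (Ill-posedness).** *For the concave wall in* (4.2) *there is a smooth real symmetric tensor $\tau$ on $\mathcal C$, vanishing for $t\le0$, such that the following holds for every $T>0$.*

(a) *There is no $h\in C^2(U_T)$ with $\operatorname{Ric}'h=0$, $h^\top=\tau$, and $h=0$ for $t\le0$.*

(b) *For no $\alpha>\frac12$ is there a family of Ricci-flat $C^2$ metrics $g_\epsilon$ on $U_T$, equal to $g_0$ for $t\le0$, such that*

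$$
g_\epsilon^\top=g_0^\top+\epsilon\tau,\qquad\|g_\epsilon-g_0\|_{C^2}=O(\epsilon^\alpha)\quad\text{as }\epsilon\to0 .
$$

*In particular, parts* (c) *and* (d) *of Theorem* 4.3 *are false without* (H2).

*Proof.* Choose a real $\varrho\in C_c^\infty((0,1))$ with $\int\varrho(t)e^{it}\,dt\ne0$, and put

$$
\tau=\sum_{\mu\ge1}e^{-\mu^{1/8}}\varrho(\mu t)\cos\big(\mu(\eta_1y_1+\eta_2y_2)\big)\,dy_1^2 .
$$

The series converges with all derivatives.

Let $\operatorname{Ein}$ denote the Einstein tensor. The first variation of the action $\int_MR+2\int_{\mathcal C}H$ in the direction $k$ is

$$
-\int_M\langle\operatorname{Ein},k\rangle+\int_{\mathcal C}\langle\Pi,k^\top\rangle,
$$

see [9]. The second variation at $g_0$ is symmetric. If $k^\top=0$ and the supports of $h$ and $k$ have compact intersection, it follows that

$$
\int_{\mathcal C}\big\langle(\operatorname{tr}K'k)\gamma-K'k,\ h^\top\big\rangle=\int_M\Big(\langle\mathsf G\operatorname{Ric}'k,h\rangle-\langle\mathsf G\operatorname{Ric}'h,k\rangle\Big). \tag{4.6}
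$$

All pairings here are bilinear.

Let $h\in C^2(U_T)$ vanish for $t\le0$ and satisfy $h^\top=\epsilon\tau$. Take $k=\psi(t)k_\mu$, where $\psi=1$ for $t\le T/2$ and $\psi=0$ near $t=T$.

By orthogonality in $y$, only the $\mu$-th term of $\tau$ contributes to the left-hand side of (4.6). For large $\mu$ this term is supported where $\psi=1$. By Lemma 4.4(a) and (c), together with $\gamma(\xi,\xi)=O(\mu^{4/3})$, the left-hand side equals

$$
C_0\,\epsilon\,\mu\,e^{-\mu^{1/8}}\Big(\int\varrho(t)e^{it}\,dt+o(1)\Big),\qquad C_0\ne0 .
$$

On the right-hand side, the terms containing derivatives of $\psi$ are $O(\mu^Ce^{-cT\mu^{1/3}/2})\|h\|_{C^0}$. Using Lemma 4.4(b) and (d), we conclude that for large $\mu$

$$
\epsilon\,e^{-\mu^{1/8}}\le C\Big(e^{-c\mu^{1/6}}\|h\|_{C^0}+\mu^C\|\operatorname{Ric}'h\|_{C^0}\Big), \tag{4.7}
$$

with constants independent of $h$, $\epsilon$ and $\mu$.

In (a) we have $\epsilon=1$ and $\operatorname{Ric}'h=0$, so (4.7) fails as $\mu\to\infty$.

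In (b) take $h=g_\epsilon-g_0$. Then $\|\operatorname{Ric}'h\|_{C^0}\le C\|h\|_{C^2}^2=O(\epsilon^{2\alpha})$. Choose $\mu=\lceil|\log\epsilon|^7\rceil$. The left-hand side of (4.7) is $\epsilon^{1+o(1)}$, while the right-hand side is at most $\epsilon^{2\alpha+o(1)}$. This is impossible for $\alpha>\frac12$. ∎

**Remark 4.6.** No gauge is imposed in Theorem 4.5, and the obstruction is local near the wall. Taking products with flat tori gives the same result for all $n\ge3$. For the metric (4.2) with all $p_a<1$, condition (H2) holds exactly when $p_0$ lies outside the closed interval with endpoints $p_1,p_2$. Theorem 4.3 then applies to the slab $1\le x\le2$. Thus permuting the exponents turns the ill-posed wall into a well-posed one.

**Remark 4.7.** The sign of $\Pi$ enters in Step 2 of Lemma 4.4. For the convex side $x\le1$ the leading equation has $\zeta^3>0$, and its only root with positive real part is real. Growth rates of order $|\xi|^{1/3}$ were found earlier for a different boundary condition, which fixes the conformal class and the mean curvature; see [4, 18]. We do not claim that every concave boundary violating (H2) is ill posed.

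## Appendix A. A Nash–Moser iteration

The following is the scheme of Moser [20], in a form close to [21]. We include the proof because Lemma 4.1 provides only an approximate Newton step.

**Proposition A.1.** *Let $g_0$ be a formal solution for which the conclusion of Lemma* 4.1 *holds. There is $a_0>0$, independent of $T$, with the following property. If*

$$
a:=\|\mathcal R(g_0)\|_{C^0(M_T)}\le a_0,
$$

*then there is $v\in\mathcal V_T$ with $\mathcal R(g_0+v)=0$ and $\|v\|_{C^m}\le C_ma^{4/5}$ for all $m$. The constants depend only on those in Lemma* 4.1 *and on bounds for $g_0$, its inverse, and its derivatives.*

*Proof.* There are operators $J_\theta$ on $\mathcal V_T$, $\theta\ge1$, satisfying

$$
\|J_\theta h\|_{C^{m+i}}\le C_m\theta^i\|h\|_{C^m}\quad(0\le i\le d),\qquad\|h-J_\theta h\|_{C^2}\le C\theta^{-8}\|h\|_{C^{10}} .
$$

To construct them, extend across $\mathcal C$ and mollify with a kernel whose moments of orders $1$ to $7$ vanish and which uses only earlier times. Then subtract a fixed cutoff extension of the boundary value. The last operation is bounded in each $C^m$. These estimates and the interpolation inequalities are uniform in $T$, since they can be taken on $(-\infty,T]\times S$.

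We may assume $a>0$. Put $\theta_0=a^{-1/10}\geq2$ and $\theta_{j+1}=\theta_j^{3/2}$. Define

$$
v_0=0,\qquad v_{j+1}=v_j+J_{\theta_j}h_j,
$$

where $h_j$ is given by Lemma 4.1 for $v_j$, and write $\mathcal R_j=\mathcal R(g_0+v_j)$. We show by induction that

$$
\|v_j\|_{C^d}\le\delta,\qquad\|\mathcal R_j\|_{C^0}\le\theta_j^{-10}. \tag{A.1}
$$

This is true for $j=0$. Suppose that it holds up to the index $j$. For $i<j$, (4.1) gives

$$
1+\|v_{i+1}\|_{C^{m+d}}\le C_m\theta_i^d\big(1+\|v_i\|_{C^{m+d}}\big).
$$

We have $\prod_{i<j}\theta_i\le\theta_j^2$, and $C_m^{\,j}\le C_m'\theta_j$ with $C'_m$ independent of $j$ and $\theta_0$. Hence, for all $m$,

$$
\|v_j\|_{C^m}+\|\mathcal R_j\|_{C^m}+\|h_j\|_{C^m}\le C_m\theta_j^{2d+1}.
$$

The exponent does not depend on $m$. Interpolating between (A.1) and this bound at a sufficiently high order gives $\|\mathcal R_j\|_{C^m}\le C_m\theta_j^{-9}$. Then $\|h_j\|_{C^0}\le C\theta_j^{-9}$ by (4.1), and a second interpolation gives

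$$
\|h_j\|_{C^m}\le C_m\theta_j^{-8}\quad\text{for all }m. \tag{A.2}
$$

The same bound holds for the earlier indices, so $\|v_{j+1}\|_{C^d}\le C\theta_0^{-8}\le\delta$ if $a_0$ is small. By Taylor's formula and (4.1),

$$
\|\mathcal R_{j+1}\|_{C^0}\le C\Big(\|\mathcal R_j\|_{C^d}^2+\|h_j-J_{\theta_j}h_j\|_{C^2}+\|J_{\theta_j}h_j\|_{C^2}^2\Big)\le C\theta_j^{-16}.
$$

For small $a_0$ this is at most $\theta_j^{-15}=\theta_{j+1}^{-10}$, which completes the induction.

By (A.2) the sequence $v_j$ converges in every $C^m$. Its limit satisfies $\mathcal R(g_0+v)=0$ and $\|v\|_{C^m}\le C_m\theta_0^{-8}=C_ma^{4/5}$. ∎
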